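\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\V}{\mathbb{V}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\PL}{P^L_{\V^\perp}}
\newcommand{\PR}{P^R_{\V^\perp}}
\newcommand{\ldim}{\underline{\dim}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\begin{document}

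\title[Limit sets and their projections in the Heisenberg group]
{Dimension of complex hyperbolic limit sets and their projections in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a Zariski dense discrete subgroup of $PU(n+1,1)$ with critical exponent $\delta$, and view its conical limit set in the Heisenberg group $\Hn$. We prove that this set has Euclidean Hausdorff dimension $\min\{\delta,n+\delta/2\}$. This leads to a formula for all non-elementary discrete subgroups. We also find the exact dimension of its left and right coset vertical projections in every direction. The main step is a dichotomy for projections along chains: almost surely, they are either essentially injective or have an image of full dimension.
\end{abstract}

\maketitle

\section{Introduction}

The projection theorems of Marstrand \cite{Mar} and Mattila \cite{Mat} determine the dimension of almost every orthogonal projection of a set, but say nothing about any particular direction. Peres and Shmerkin \cite{PS} and Hochman and Shmerkin \cite{HS} showed that dynamical structure can remove all the exceptions. The Euclidean picture is the following.

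\begin{theorem}[\cite{Mar,Mat,HS}]\label{euclid}
Let $A\subset\R^d$ be a Borel set and let $1\le k<d$.
\begin{enumerate}
\item Almost every orthogonal projection of $A$ to a $k$-plane has dimension $\min\{\dim A,k\}$.
\item If $A$ is a strongly separated self-similar set whose rotations generate a dense subgroup of $SO(d)$, then $\dim f(A)=\min\{\dim A,k\}$ for every $C^1$ submersion $f:\R^d\to\R^k$.
\end{enumerate}
\end{theorem}

Analogues of the first part in the Heisenberg group were introduced in \cite{BDFMT,BFMT} and developed in \cite{HHR,FO,Har1,Har2}. Harris, Huynh and Rom\'an-Garc\'ia \cite{HHR} studied them by comparing Euclidean and Heisenberg dimension. They noted that the worst case for this comparison and the worst case for the projection might not occur together, and they asked about sets with special structure. In this paper we solve both the comparison problem and the projection problem for limit sets of complex hyperbolic Kleinian groups. The result is a Heisenberg analogue of the second part of Theorem~\ref{euclid}.

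We use the conventions of \cite{HHR}. For $n\ge1$, the group $\Hn$ is $\C^n\times\R$ with product
\[
(z,t)*(w,s)=\left(z+w,\,t+s+\tfrac12\omega(z,w)\right),\qquad \omega(z,w)=\operatorname{Im}(\bar z\cdot w).
\]
The Kor\'anyi metric is $d(p,q)=\|q^{-1}p\|$, where $\|(z,t)\|^4=|z|^4+16t^2$. We write $D_\lambda(z,t)=(\lambda z,\lambda^2t)$ and $\pi(z,t)=z$. A matrix $R\in U(n)$ acts by $R(z,t)=(Rz,t)$. The horizontal plane at $p$ is $p*(\C^n\times\{0\})$. The Euclidean and Kor\'anyi Hausdorff dimensions satisfy the Dimension Comparison Principle \cite{BRSC,BTW},
\begin{equation}\label{compare}
\max\{\dim_EA,\,2\dim_EA-2n\}\le\dim_{\Hn}A\le\min\{2\dim_EA,\,\dim_EA+1\},
\end{equation}
and for general sets nothing more can be said.

For $1\le m\le n$, let $G_h(n,m)$ be the set of real $m$-planes $V\subset\C^n$ on which $\omega$ vanishes. Put $\V=V\times\{0\}$ and $\V^\perp=V^\perp\times\R$. Denoting orthogonal projection onto $W$ by $\pi_W$, the left and right coset projections are
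\begin{equation}\label{cosets}
\begin{aligned}
\PL(z,t)&=\left(\pi_{V^\perp}z,\ t+\tfrac12\omega(\pi_Vz,\pi_{V^\perp}z)\right),\\
\PR(z,t)&=\left(\pi_{V^\perp}z,\ t-\tfrac12\omega(\pi_Vz,\pi_{V^\perp}z)\right).
\end{aligned}
\end{equation}
The second identifies $\V^\perp$ with $\V\backslash\Hn$, and $\dim_{\V\backslash\Hn}$ refers to the quotient of the Carnot--Carath\'eodory metric.

The sphere $\Hn\cup\{\infty\}$ is the boundary of complex hyperbolic $(n+1)$-space, whose holomorphic isometry group is $G=PU(n+1,1)$. Normalize the curvature to lie in $[-4,-1]$, fix a base point $o$, and let $|g|$ be the hyperbolic distance from $o$ to $go$. The \emph{critical exponent} $\delta$ of a discrete subgroup $\Gamma<G$ is the abscissa of convergence of $\sum_{g\in\Gamma}e^{-s|g|}$. A boundary point is \emph{conical} if infinitely many points of $\Gamma o$ lie within a bounded distance of a geodesic ray ending there. Let $\Lambda$ be the set of conical points in $\Hn$. When $\Gamma$ is geometrically finite, $\Lambda$ differs from the full limit set by a countable set. For every non-elementary $\Gamma$,
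\begin{equation}\label{bishopjones}
\dim_{\Hn}\Lambda=\delta>0;
\end{equation}
see \cite{Cor,BJ,Pau}. The action of $G$ is not conformal for the Euclidean (or spherical) metric, so the methods behind \eqref{bishopjones} do not give $\dim_E\Lambda$. Our main result is the following. Zariski density always refers to $G$ as a real algebraic group.

\begin{theorem}\label{main}
If $\Gamma<G$ is discrete and Zariski dense, then
\[
\dim_E\Lambda=\begin{cases}\delta&\text{if }\delta\in(0,2n],\\ n+\delta/2&\text{if }\delta\in[2n,2n+2].\end{cases}
\]
\end{theorem}

Thus the lower bound in \eqref{compare} is always attained. The group need not be finitely generated, and the theorem also settles the case of groups that are not Zariski dense.

\begin{corollary}\label{allgroups}
Let $\Gamma<G$ be discrete and non-elementary, and let $\Sigma$ be the smallest totally geodesic subspace whose boundary contains the limit set. If $\Sigma$ is totally real, then $\dim_E\Lambda=\delta$. Otherwise $\Sigma$ is complex, of complex dimension $l+1$ with $0\le l\le n$, and $\dim_E\Lambda=\min\{\delta,l+\delta/2\}$.
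\end{corollary}

The next two theorems describe the projections of $\Lambda$.

\begin{theorem}\label{smooth}
Let $\Gamma<G$ be discrete and Zariski dense, let $O\subset\Hn$ be open, and let $f:O\to\R^k$ be $C^1$. Suppose that at some point of $\Lambda\cap O$ the derivative of $f$ maps the horizontal plane onto $\R^k$. Then $\dim f(\Lambda\cap O)=\min\{\delta,k\}$.
\end{theorem}

This applies to $\pi$, to every horizontal projection $\pi_V\circ\pi$, and to the Kor\'anyi distance from any point.

\begin{theorem}\label{coset}
Let $\Gamma<G$ be discrete and Zariski dense, and let $1\le m\le n$. For \emph{every} $V\in G_h(n,m)$,
\begin{align}
\dim_E\PR(\Lambda)&=\dim_{\V\backslash\Hn}\PR(\Lambda)=\min\{\delta,2n+1-m\},\label{right}\\
\dim_E\PL(\Lambda)&=\begin{cases}\delta&\text{if }\delta\in(0,2n-m],\\ (\delta+2n-m)/2&\text{if }\delta\in[2n-m,2n+2-m],\\ 2n+1-m&\text{if }\delta\in[2n+2-m,2n+2],\end{cases}\label{leftE}\\
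\dim_{\Hn}\PL(\Lambda)&=\begin{cases}2\delta&\text{if }\delta\in(0,1],\\ \delta+1&\text{if }\delta\in[1,2n-m],\\ (\delta+2n+2-m)/2&\text{if }\delta\in[2n-m,2n+2-m],\\ 2n+2-m&\text{if }\delta\in[2n+2-m,2n+2].\end{cases}\label{leftH}
\end{align}
\end{theorem}

Each value is the largest possible for a set of Kor\'anyi dimension $\delta$. By contrast, for general Borel sets of dimension $\delta\in[2,2n+1-m]$, the sharp almost sure lower bound for right coset projections is $\delta-1$ \cite[Theorem~1.2]{HHR}. For limit sets, \eqref{right} gives equality in \cite[Conjecture~1.5]{HHR}, and \eqref{leftH} gives the dimension inequality of \cite[Conjecture~1.4]{HHR}, in both cases with no exceptional directions. We make no claim about those conjectures for arbitrary Borel sets.

The closest earlier work is by Dufloux \cite{Duf1}. He proved that $\dim_E\Lambda=\delta$ for a class of Schottky groups which he called well-positioned. For more general groups he gave a lower bound involving the dimension of the Patterson--Sullivan measure along chains, which are the boundaries of complex geodesics. Pozzetti, Sambarino and Wienhard \cite{PSW} obtained $\dim_E\Lambda=\delta$ under a hyperconvexity assumption. Projections along chains were treated in \cite{Duf2} for Schottky groups in good position, and in \cite{DS} for random sets. The geometric hypotheses in \cite{Duf1,PSW,Duf2} limit how a chain can meet the limit set. To our knowledge, Theorem~\ref{main} was not known without such hypotheses, even for convex cocompact subgroups of $PU(2,1)$. Formulas of the same kind were proved for planar self-affine sets by B\'ar\'any, Hochman and Rapaport \cite{BHR}, and for Anosov subgroups of $SL_3(\R)$ by Li, Pan and Xu \cite{LPX}, using inverse theorems for entropy.

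Our proof does not use an inverse theorem. Its main step is Proposition~\ref{dichotomy}. Suppose that two typical points lie on one chain through a typical centre of projection. A small change of the centre moves their images apart, and this forces a tangent measure of the projection to be periodic. The projection therefore has full dimension. The comparison of two nearby typical configurations is in the spirit of Ratner's shearing argument \cite{Rat}. That small but well spread sets of centres can behave like generic ones is also the theme of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. The other steps adapt known methods. We pass to a subsystem as in \cite{BJ}, use the telescoping argument of Feng and Hu \cite{FH}, and go from typical directions to all directions by a form of the local entropy averages of \cite{PS,HS}.

\section{M\"obius maps and chain projections in \texorpdfstring{$\Hn$}{the Heisenberg group}}

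From now on $\Gamma$ is discrete and Zariski dense. We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\sim B$ if also $B\lesssim A$. Balls in $\Hn$ are Kor\'anyi balls unless stated otherwise. Pushforward of measures is denoted by $\#$.

\subsection{The M\"obius group}
Put $\theta(z,t)=|z|^2+4it$, so that $\|p\|^2=|\theta(p)|$. For $x=(z,t)$ and $\xi=(w,s)$,
\begin{equation}\label{theta}
\theta(\xi^{-1}x)=\theta(x)+\overline{\theta(\xi)}-2\bar w\cdot z .
\end{equation}
Send $x$ to $[\theta(x):z:1]$ and $\infty$ to $[1:0:0]$. This identifies $\Hn\cup\{\infty\}$ with the null lines of the Hermitian form $a_0\bar b_{n+1}+a_{n+1}\bar b_0-2\sum_{j=1}^na_j\bar b_j$, whose projective unitary group is $G$ (see \cite{Gol}). The stabilizer of $\infty$ consists of the similarities $x\mapsto q*D_\lambda Rx$. Exchanging the first and last coordinates gives the inversion $J\in G$, which satisfies
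\[
\pi(Jx)=\frac{\pi(x)}{\theta(x)},\qquad \theta(Jx)=\frac1{\theta(x)},\qquad d(Jx,Jy)=\frac{d(x,y)}{\|x\|\,\|y\|}.
\]
For $\xi\in\Hn$ define
\[
h_\xi(x)=J(\xi^{-1}x),\qquad \Pi_\xi=\pi\circ h_\xi .
\]
Then $h_\xi(\xi)=\infty$, and the fibres of $\Pi_\xi$ are the chains through $\xi$.

If $g\in G$ does not fix $\infty$, there are unique $\lambda(g)>0$ and $R(g)\in U(n)$ with
\begin{equation}\label{ford}
gx=(g\infty)*D_{\lambda(g)}R(g)\,h_{g^{-1}\infty}(x).
\end{equation}
Consequently
\begin{equation}\label{distortion}
d(gx,gy)=\frac{\lambda(g)\,d(x,y)}{d(x,g^{-1}\infty)\,d(y,g^{-1}\infty)},\qquad d(gx,g\infty)=\frac{\lambda(g)}{d(x,g^{-1}\infty)},
\end{equation}
and $\lambda(g^{-1})=\lambda(g)$. For $\xi\ne g\infty$, applying \eqref{ford} to $h_\xi g$ gives
\begin{equation}\label{equivariance}
\Pi_\xi\circ g=S\circ\Pi_{g^{-1}\xi},
\end{equation}
where $S$ is a Euclidean similarity. By \eqref{distortion}, its ratio is $\lambda(g)/d(\xi,g\infty)^2$.

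We will use the following fact. A nonempty subset of the sphere which is mapped into itself by a Zariski dense semigroup has a $G$-invariant Zariski closure. It therefore lies in no proper real algebraic subset.

\subsection{A contracting subsystem}\label{subsystem}
The next lemma is proved in Appendix~\ref{construction}.

\begin{lemma}\label{system}
Let $0<\epsilon<\min\{1,\delta\}/10$. There are disjoint compact sets $X,Y\subset\Hn$ with nonempty interior, a finite set $\A\subset\Gamma$, and constants $\rho\in(0,1)$ and $C_0\ge1$, with the following properties.
\begin{enumerate}[(a)]
\item $C_0^{-1}\le d(x,\xi)^2\le C_0$ for $x\in X$ and $\xi\in Y$. Each $g\in\A$ maps $X\cup\{\infty\}$ into $X$, and $g^{-1}$ maps $Y\cup\{\infty\}$ into the interior of $Y$.
\item $C_0\rho^{1+\epsilon}\le\lambda(g)\le\rho/C_0$ for $g\in\A$.
\item $N:=\#\A\ge\rho^{-(\delta-\epsilon)}$, and a set of diameter at most $\rho$ meets $gX$ for at most $\rho^{-\epsilon}$ elements $g\in\A$.
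\item $\A$ generates a Zariski dense semigroup.
\end{enumerate}
\end{lemma}

Fix such a system; implicit constants may depend on it. By \eqref{distortion}, each $g\in\A$ multiplies distances in $X$ by factors in $[\rho^{1+\epsilon},\rho]$, and $g^{-1}$ does the same in $Y$. For $\xi\in Y$, the ratio in \eqref{equivariance} lies in the same interval. The maps $h_\xi$ with $\xi\in Y$ are $C_0$-bi-Lipschitz on $X$.

For a word $u$ in the letters $\A$, let $|u|$ be its length and $g_u$ its product. Up to a factor $C_0$, both $g_u$ on $X$ and $g_u^{-1}$ on $Y$ multiply distances by $\lambda(g_u)$. In particular,
\begin{equation}\label{words}
\rho^{(1+\epsilon)|u|}\lesssim\lambda(g_u)\lesssim\rho^{|u|}.
\end{equation}

Let $\Prob$ be the uniform product measure on sequences $\bg=(g_j)_{j\in\mathbb Z}$ in $\A$, and let $\sigma$ be the left shift. Define
\[
x(\bg)=\lim_{j\to\infty}g_1\cdots g_j\infty\in X,\qquad
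\xi(\bg)=\lim_{j\to\infty}g_0^{-1}g_{-1}^{-1}\cdots g_{-j}^{-1}\infty\in Y .
\]
These random points are independent. Denote their laws by $\mu$ and $\kappa$ respectively. The shift replaces $(\xi,x)$ by $(g_1^{-1}\xi,g_1^{-1}x)$.

Every $x(\bg)$ belongs to $\Lambda$. Indeed, $(g_1\cdots g_j)^{-1}$ takes the geodesic from $\infty$ to $x(\bg)$ to a geodesic joining $Y$ to $X$, which passes within a bounded distance of $o$. Moreover $g_1\cdots g_jo\to x(\bg)$ by \eqref{ford}.

Set $\delta'=(\delta-3\epsilon)/(1+\epsilon)$. By (c) and induction, a set of diameter at most $\rho^{(1+\epsilon)k}$ meets $g_uX$ for at most $\rho^{-\epsilon k}$ words $u$ of length $k$. Hence
\begin{equation}\label{frostman}
\mu(B(x,r))\lesssim r^{\delta'}\qquad\text{for all }x\in\Hn\text{ and }r>0 .
\end{equation}

\section{Dimension distortion by chain projections}

For $\xi\in Y$ let $\nu_\xi=\Pi_{\xi\#}\mu$, a measure on $\C^n$. The lower local dimension of a measure $\nu$ at $z$ is
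\[
\ldim(\nu,z)=\liminf_{r\to0}\frac{\log\nu(B(z,r))}{\log r}.
\]

The first lemma says that, at every scale, the centre $\xi$ can be moved in $2n$ independent horizontal directions. Fix a past $(g_j)_{j\le0}$, with associated point $\xi$. For $j\ge1$ put
\[
G_j=g_0^{-1}\cdots g_{-j+1}^{-1},\qquad\lambda_j=\lambda(G_j),\qquad\kappa_j=G_{j\#}\kappa .
\]
Thus $\kappa_j$ is the conditional law of $\xi$ given the last $j$ letters of the past. We have $\lambda_{j+1}\sim\lambda_j$ and $\lambda_j\to0$.

\begin{lemma}\label{spread}
There is $c>0$, independent of the past and of $j$, such that every Borel set $\E$ with $\kappa_j(\E)>1-c$ contains points $\xi_1,\dots,\xi_{2n}$ satisfying
\[
d(\xi_k,\xi)\lesssim\lambda_j,\qquad \left|\det\nolimits_\R\big(\pi(\xi_k)-\pi(\xi)\big)_{k=1}^{2n}\right|\ge(c\lambda_j)^{2n}.
\]
\end{lemma}

\begin{proof}
The set $\supp\kappa$ is mapped into itself by $\A^{-1}$, so it lies in no proper real algebraic subset. Hence, for $y\in X$, the set $\Pi_y(\supp\kappa)$ lies in no real affine hyperplane. By compactness there is $c>0$ such that
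\[
\kappa\{\xi':\dist(\Pi_y\xi',H)>c\}\ge c
\]
for all $y\in X$ and all real affine hyperplanes $H$. By \eqref{ford}, $\pi\circ G_j$ is $\Pi_y$ followed by a similarity of ratio $\lambda_j$, where $y=G_j^{-1}\infty\in X$. So for every $H$,
\[
\kappa_j\{\xi':\dist(\pi(\xi'),H)>c\lambda_j\}\ge c .
\]
Choose $\xi_k\in\E\cap G_jY$ successively, with $\pi(\xi_k)$ at distance more than $c\lambda_j$ from a hyperplane containing $\pi(\xi),\pi(\xi_1),\dots,\pi(\xi_{k-1})$. This gives the determinant bound. The other bound holds because $\xi\in G_jY$ and $\diam G_jY\lesssim\lambda_j$.
\end{proof}

\begin{proposition}\label{dichotomy}
For almost every past there is a Borel set $T\subset X$, with $\mu(T)=1$, that has the following property. If $x,x'\in T$ are distinct and $\Pi_\xi x=\Pi_\xi x'=z$, then $\ldim(\nu_\xi,z)\ge2n$.
\end{proposition}

\begin{proof}
\emph{Step 1: the set $T$.} Let $A$ range over a countable base for the topology of $X$, and put $\nu^A_\xi=\Pi_{\xi\#}(\mu|_A)$. For positive rationals $a,\tau,r_0$, let $\E(A,a,\tau,r_0)$ be the Borel set of pairs $(\xi,x)$ such that
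\begin{equation}\label{lebesgue}
|\nu_\xi^A-a\nu_\xi|(B(\Pi_\xi x,r))\le\tau a\,\nu_\xi(B(\Pi_\xi x,r))\qquad\text{for all }r\le r_0 .
\end{equation}
Here $|\cdot|$ denotes the total variation measure.

Fix $\xi$. For $\mu$-a.e.\ $x\in A$, the density $d\nu^A_\xi/d\nu_\xi$ is positive at $\Pi_\xi x$ and has a Lebesgue point there. So for $\mu$-a.e.\ $x$:
\begin{enumerate}[(i)]
\item for every $A\ni x$ and every $\tau$, there are $a$ and $r_0$ with $(\xi,x)\in\E(A,a,\tau,r_0)$.
\end{enumerate}
Now fix $x$ instead. By the martingale convergence theorem, for almost every past:
\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item if one of the countably many sets $\E=\E(A,a,\tau,r_0)$ contains $(\xi,x)$, then $\kappa_j\{\xi':(\xi',x)\in\E\}\to1$ as $j\to\infty$.
\end{enumerate}
By Fubini's theorem, for almost every past both statements hold for $\mu$-a.e.\ $x$. Let $T$ be the set of such points in $\supp\mu$.

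\emph{Step 2: a tangent measure.} Let $x,x',z$ be as in the statement, write $\nu=\nu_\xi$, and suppose that $\ldim(\nu,z)<\beta<2n$. Then $r^{-\beta}\nu(B(z,r))$ is unbounded as $r\to0$. Choose $r_i\ge1/i$ at which this function is at least half of its supremum over $[1/i,\infty)$. Then $r_i\to0$, and with $M_i=\nu(B(z,r_i))$,
\begin{equation}\label{growth}
\nu(B(z,Kr_i))\le2K^\beta M_i\qquad\text{for all }K\ge1 .
\end{equation}
Along a subsequence, the measures $M_i^{-1}\nu(z+r_i\,\cdot\,)$ converge weakly to a nonzero Radon measure $\nu_\infty$. It satisfies $\nu_\infty(B(0,K))\le2K^\beta$ for $K\ge1$. We will show that $\nu_\infty$ is invariant under $2n$ linearly independent translations. This implies $\nu_\infty(B(0,K))\gtrsim K^{2n}$ for large $K$, which is a contradiction.

\emph{Step 3: moving the centre.} For each $i\ge2$ take base sets $A\ni x$ and $A'\ni x'$ of diameter less than $1/i$. By (i), there are $a$, $a'$ and $r_0$, depending on $i$, such that both conditions
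\begin{equation}\label{both}
(\xi',x)\in\E(A,a,1/i,r_0),\qquad(\xi',x')\in\E(A',a',1/i,r_0)
\end{equation}
hold for $\xi'=\xi$. Choose $j=j(i)$ with $\lambda_j\sim r_i$. By (ii), after passing to a rapidly decreasing subsequence of the radii, we may assume that $ir_i<r_0$ and that \eqref{both} holds on a set of $\kappa_j$-measure greater than $1-c$.

Lemma~\ref{spread} gives $2n$ points $\xi'$ in this set with $d(\xi',\xi)\lesssim r_i$. Passing to a further subsequence, the corresponding vectors $(\pi(\xi')-\pi(\xi))/r_i$ converge to a real basis of $\C^n$. Fix one of these $2n$ sequences, put $w=\pi(\xi')-\pi(\xi)$, and let $w_\infty=\lim w/r_i$.

For $y\in X$, apply \eqref{theta} to the points $\xi^{-1}y$ and $\xi^{-1}\xi'$. Since $|\theta(\xi^{-1}\xi')|\lesssim r_i^2$, we get
\[
\Pi_{\xi'}y=\frac{\pi(\xi^{-1}y)-w}{\theta(\xi^{-1}y)-2\bar w\cdot\pi(\xi^{-1}y)+O(r_i^2)}=\Pi_\xi y+v(y)+O(r_i^2),
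\]
where
\begin{equation}\label{drift}
v(y)=-\theta(h_\xi y)\,w+2(\bar w\cdot\Pi_\xi y)\,\Pi_\xi y .
\end{equation}
The function $v$ has supremum and Lipschitz constant $O(r_i)$ on $X$. Therefore
\begin{equation}\label{shift}
\begin{aligned}
\Pi_{\xi'}y&=\Pi_\xi y+O(r_i)&&\text{for }y\in X,\\
\Pi_{\xi'}y&=\Pi_\xi y+v(x)+o(r_i)&&\text{uniformly for }y\in A .
\end{aligned}
\end{equation}

\emph{Step 4: invariance.} Fix $K\ge1$ and let $i$ be large. By \eqref{lebesgue} for $(\xi,x)$ and by \eqref{growth}, we have $\nu^A_\xi(B(z,Kr_i))\lesssim_KaM_i$. By \eqref{shift}, it follows that $\nu^A_{\xi'}(B(\Pi_{\xi'}x,Kr_i))\lesssim_KaM_i$. Then \eqref{lebesgue} for $(\xi',x)$ gives $\nu_{\xi'}(B(\Pi_{\xi'}x,Kr_i))\lesssim_KM_i$.

Let $\varphi$ be Lipschitz with compact support, and put $\varphi_i(\zeta)=\varphi((\zeta-z)/r_i)$. Use in turn \eqref{lebesgue} for $(\xi',x)$, then \eqref{shift}, then \eqref{lebesgue} for $(\xi,x)$. The mass bounds just proved control the errors, and we obtain
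\begin{align*}
\int\varphi_i\,d\nu_{\xi'}&=\frac1a\int\varphi_i\,d\nu^A_{\xi'}+o(M_i)\\
&=\frac1a\int\varphi_i(\zeta+v(x))\,d\nu^A_\xi(\zeta)+o(M_i)\\
&=\int\varphi_i(\zeta+v(x))\,d\nu(\zeta)+o(M_i).
\end{align*}
The same argument applies to $x'$, $A'$ and $a'$, and the left side is unchanged. Dividing by $M_i$ and taking the limit shows that $\nu_\infty$ is invariant under translation by $\lim(v(x)-v(x'))/r_i$. Since $\Pi_\xi x=\Pi_\xi x'$, the second terms in \eqref{drift} cancel, and this vector is
\[
\big(\theta(h_\xi x')-\theta(h_\xi x)\big)\,w_\infty .
\]
The scalar factor is nonzero, because $h_\xi x$ and $h_\xi x'$ are distinct points with the same image under $\pi$. It is the same for all $2n$ vectors $w_\infty$. This gives the required translations.
\end{proof}

\begin{proposition}\label{chains}
For $\kappa\times\mu$-a.e.\ $(\xi,x)$, we have $\ldim(\nu_\xi,\Pi_\xi x)\ge\min\{\delta',2n\}$.
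\end{proposition}

\begin{proof}
For $g\in\A$ put $\nu_{\xi,g}=N^{-1}(\Pi_\xi\circ g)_\#\mu$, so that $\nu_\xi=\sum_g\nu_{\xi,g}$. With $(\xi,x)=(\xi(\bg),x(\bg))$, define
\[
M(\bg,r)=\nu_\xi(B(\Pi_\xi x,r)),\qquad\psi(\bg,r)=\log\frac{\nu_\xi(B(\Pi_\xi x,r))}{\nu_{\xi,g_1}(B(\Pi_\xi x,r))}\ge0 .
\]
By \eqref{equivariance}, there is $\lambda=\lambda(\bg)\in[\rho^{1+\epsilon},\rho]$ such that
\begin{equation}\label{telescope}
M(\bg,r)=N^{-1}e^{\psi(\bg,r)}M(\sigma\bg,r/\lambda).
\end{equation}
By differentiation of measures, $\psi(\bg,r)$ converges almost surely as $r\to0$. The limit $\psi(\bg)$ is minus the logarithm of $d\nu_{\xi,g_1}/d\nu_\xi$ at $\Pi_\xi x$. The Besicovitch covering theorem gives, for each $\xi$, $g$ and $t>0$,
\[
\nu_{\xi,g}\{z:\nu_{\xi,g}(B(z,r))<e^{-t}\nu_\xi(B(z,r))\text{ for some }r\}\lesssim e^{-t}.
\]
Hence $\sup_r\psi(\cdot,r)$ is integrable. In particular, \eqref{telescope} shows that $\ldim(\nu_\xi,\Pi_\xi x)$ is shift invariant. By ergodicity it is almost surely equal to a constant $\alpha$.

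Suppose that $\alpha<2n$. By Proposition~\ref{dichotomy}, for almost every past the map $\Pi_\xi$ is injective on a set $T'$ of full $\mu$-measure, which we may take to be a countable union of compact sets. The measure $\nu_{\xi,g}$ is carried by $\Pi_\xi(T'\cap gX)$. By Lemma~\ref{system}(c), each point lies in at most $\rho^{-\epsilon}$ of these sets. So at $\nu_\xi$-a.e.\ point, the probability vector $(d\nu_{\xi,g}/d\nu_\xi)_{g\in\A}$ has at most $\rho^{-\epsilon}$ nonzero entries. Its average entropy is $\int\psi\,d\Prob$, and therefore
\[
\int\psi\,d\Prob\le\epsilon\log(1/\rho).
\]
By dominated convergence there is $r_0>0$ such that $\Psi=\sup_{r\le r_0}\psi(\cdot,r)$ has integral at most $2\epsilon\log(1/\rho)$. Iterating \eqref{telescope} $k$ times gives
\[
M\big(\bg,r_0\rho^{(1+\epsilon)k}\big)\le N^{-k}\exp\sum_{j=0}^{k-1}\Psi(\sigma^j\bg).
\]
The ergodic theorem and the bound $N\ge\rho^{-(\delta-\epsilon)}$ now give $\alpha\ge(\delta-3\epsilon)/(1+\epsilon)=\delta'$.
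\end{proof}

\section{Dimension distortion in every direction}

We first bound the mass near a typical coset of a homogeneous subgroup. We then apply this bound at many scales to an arbitrary set that stays close to such cosets.

\subsection{Typical tubes}
Let $\St=Y\times U(n)$, and let $\tilde\kappa$ be the product of $\kappa$ with Haar probability measure. For $s=(\xi,R)\in\St$ put $h_s=Rh_\xi$.

A proper homogeneous subgroup $\K$ of $\Hn$ is either horizontal (trivial, or one of the groups $\V$) or vertical (of the form $W\times\R$). Put $\codim\K=2n+2-\dim_{\Hn}\K$, and define
\[
\tau_\K(s,x,r)=\mu\{y:\dist(h_sy,(h_sx)\K)\le r\}.
\]

\begin{lemma}\label{typical}
If $0<\beta<\min\{\delta',\codim\K\}$, then
\[
\lim_{r\to0}(\tilde\kappa\times\mu)\{(s,x):\tau_\K(s,x,r)\ge r^\beta\}=0 .
\]
\end{lemma}

\begin{proof}
For trivial $\K$ this follows from \eqref{frostman}. For $\K=\V$, apply Lemma~\ref{tube} of Appendix~\ref{tubes} to $h_{\xi\#}\mu$, and use Markov's inequality.

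Now let $\K=W\times\R$, and put $k=\codim\K=\dim W^\perp\le2n$. Then
\[
\dist(h_sy,(h_sx)\K)=|\pi_{W^\perp}R(\Pi_\xi y-\Pi_\xi x)| .
\]
The group $U(n)$ is transitive on the unit sphere. So for $\zeta\neq0$, the Haar measure of $\{R:|\pi_{W^\perp}R\zeta|\le r\}$ is $\lesssim\min\{1,(r/|\zeta|)^k\}$. Choose $\beta<\beta'<\min\{\delta',k\}$. Then
\[
\int_{U(n)}\tau_\K((\xi,R),x,r)\,dR\lesssim r^{\beta'}\int|\zeta-\Pi_\xi x|^{-\beta'}\,d\nu_\xi(\zeta).
\]
The last integral is finite for almost every $(\xi,x)$, by Proposition~\ref{chains}. Markov's inequality and dominated convergence finish the proof.
\end{proof}

\subsection{Equidistribution}
Let $G_0$ be the group generated by the left translations and the dilations of $\Hn$. If $s=(\xi,R)\in\St$ and $g$ is a product of letters, then \eqref{ford} gives a unique $s\cdot g\in\St$ with
\[
h_sg\in G_0h_{s\cdot g}.
\]
Explicitly, $s\cdot g=(g^{-1}\xi,R\,R(h_\xi g))$. This defines a continuous right action of the semigroup on $\St$.

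We use two known results. The first is due to Guivarc'h and Raugi \cite{GR}; see also \cite{BQ}. Let $KAN$ be an Iwasawa decomposition of a connected semisimple real algebraic group, and let $M$ be the centralizer of $A$ in $K$. If the support of a random walk generates a Zariski dense semigroup, then every stationary probability measure on the quotient by $AN$ is invariant under the right action of the identity component of $M$. For our group $G$ we have $AN=G_0$ and $M=U(n)$, which is connected.

The second is Breiman's law of large numbers \cite{Bre}. If a Feller Markov chain on a compact metric space has a unique stationary probability measure, then from every starting point almost every trajectory is equidistributed for that measure.

\begin{lemma}\label{equidistribution}
Fix $\ell\ge1$ and $s_0\in\St$. Put $s_j=s_0\cdot(g_1\cdots g_{j\ell})$ and $x_j=x(\sigma^{j\ell}\bg)$. Almost surely, the sequence $(s_j,x_j)$ is equidistributed for $\tilde\kappa\times\mu$.
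\end{lemma}

\begin{proof}
The Zariski closure of the semigroup generated by the words of length $\ell$ is a subgroup of finite index in $G$, so it equals $G$. The map $s\mapsto h_s^{-1}G_0$ embeds $\St$ in $G/G_0$. It turns $s\mapsto s\cdot g$ into left multiplication by $g^{-1}$. Hence every stationary measure of the chain $(s_j)$ is the product of a measure on $Y$ with Haar measure. The measure on $Y$ is $\kappa$, since the maps $g^{-1}$ contract $Y$. By Breiman's theorem, $(s_j)$ is almost surely equidistributed for $\tilde\kappa$.

Let $\varphi$ be continuous on $\St\times X$. Replacing $x_j$ by $g_{j\ell+1}\cdots g_{(j+p)\ell}\infty$ changes $\varphi(s_j,x_j)$ by a uniformly small amount if $p$ is large. From the modified term, subtract its conditional expectation given $g_1,\dots,g_{j\ell}$. Along each residue class of $j$ modulo $p$ this gives bounded martingale differences, whose averages tend to zero almost surely. The conditional expectation is uniformly close to $\int\varphi(s_j,x)\,d\mu(x)$. Letting $p\to\infty$ proves the lemma.
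\end{proof}

\subsection{A Frostman measure}
All our lower bounds come from the following statement.

\begin{proposition}\label{master}
Let $\K_1,\dots,\K_l$ be proper homogeneous subgroups of $\Hn$, let $0=b_0<b_1<\dots<b_l$, and let
\begin{equation}\label{exponent}
0<\beta<\sum_{i=1}^l(b_i-b_{i-1})\min\{\delta,\codim\K_i\}.
\end{equation}
There is $\eta>0$ such that, for every open set $O$ meeting $\Lambda$, some nonzero finite measure $\mathfrak m$ with compact support in $\Lambda\cap O$ has the following property. If $C\ge1$, $0<r<1$, and $Z$ is a Borel set with
\begin{equation}\label{flat}
\dist(y,x\K_i)\le\eta\,d(x,y)+Cr^{b_i}\qquad\text{for all }x,y\in Z\text{ and all }i,
\end{equation}
then $\mathfrak m(Z)\lesssim r^\beta$. The implicit constant may depend on $C$, but not on $Z$ or $r$.
\end{proposition}

\begin{proof}
Fix the system of Section~\ref{subsystem} with a small $\epsilon$, and put
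\[
\beta_i=\min\{\delta',\codim\K_i\}-\epsilon>0 .
\]
For an integer $\ell\ge1$ let $r_*=\rho^{(1-\epsilon)\ell}$, and define
\[
\mathcal G=\{(s,x)\in\St\times X:\tau_{\K_i}(s,x,r_*)<r_*^{\beta_i}\text{ for all }i\}.
\]
This set is open, because $\tau_{\K_i}$ is upper semicontinuous in $(s,x)$. By Lemma~\ref{typical} we can fix $\ell$ so large that
\[
(\tilde\kappa\times\mu)(\mathcal G)>1-\epsilon,\qquad\rho^{-\epsilon\ell}\ge2,\qquad C_0\rho^\ell\diam X\le r_*/2 .
\]
Set $\eta=r_*/(4C_0\diam X)$.

\emph{The measure.} We claim that some $\gamma\in\Gamma$ satisfies $\gamma X\subset O$ and $\gamma^{-1}\infty\in Y$. Fix a sequence $\bg$. Orbits are dense in the limit set, so $\gamma'x(\bg)\in O$ for some $\gamma'\in\Gamma$. Put $\gamma=\gamma'g_1\cdots g_j$. For large $j$ we have $\gamma X\subset O$. Since $\gamma'^{-1}\infty\ne x(\bg)$, formula \eqref{distortion} shows that the distance from $\gamma^{-1}\infty$ to $(g_1\cdots g_j)^{-1}\infty$ tends to zero. Lemma~\ref{system}(a) then gives $\gamma^{-1}\infty\in Y$, which proves the claim.

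Let $s_0=(\gamma^{-1}\infty,R(\gamma))$. For every word $u$, the map $\gamma g_u$ is $h_{s_0\cdot g_u}$ followed by a dilation and a left translation. By \eqref{words}, the dilation factor satisfies
\[
\lambda(\gamma g_u)\gtrsim\rho^{(1+\epsilon)|u|}.
\]
Call $j$ \emph{good} for $\bg$ if $(s_j,x_j)\in\mathcal G$. By Lemma~\ref{equidistribution}, there is a set $E$ of positive probability on which, for all $k$ beyond a fixed threshold, at most $\epsilon k$ of the indices $j<k$ are not good. Let $\mathfrak m$ be the image of $\Prob|_E$ under $\bg\mapsto\gamma x(\bg)$.

\emph{One step.} Let $Z$ satisfy \eqref{flat}. We may assume that $r$ is small. Let $k_i$ be the largest integer with $\rho^{(1+\epsilon)\ell k_i}\ge r^{b_i}$, so that $k_0=0$. There is $j_0$, independent of $Z$ and $r$, such that
\[
Cr^{b_i}/\lambda(\gamma g_u)\le r_*/4\qquad\text{whenever }|u|=j\ell\text{ and }j<k_i-j_0 .
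\]
Fix such a $j$. Suppose that $\gamma x(\bg)\in Z$ and that $j$ is good for $\bg$. Let $u=(g_1,\dots,g_{j\ell})$, and write $s=s_j$.

Left translations and dilations permute the left cosets of $\K_i$. So if $y\in X$ and $\gamma g_uy\in Z$, dividing \eqref{flat} by $\lambda(\gamma g_u)$ gives
\[
\dist(h_sy,(h_sx_j)\K_i)\le\eta\,C_0\diam X+r_*/4=r_*/2 .
\]
If $|v|=\ell$, then $\diam h_s(g_vX)\le r_*/2$. Hence, if $\gamma g_ug_vX$ meets $Z$, all of $g_vX$ lies in the set whose measure is $\tau_{\K_i}(s,x_j,r_*)$. Since $\mu=N^{-\ell}\sum_{|v|=\ell}g_{v\#}\mu$, we conclude that
\begin{equation}\label{branching}
\#\{v:|v|=\ell,\ \gamma g_ug_vX\cap Z\ne\varnothing\}\le N^\ell r_*^{\beta_i}.
\end{equation}

\emph{Counting.} Put $k=k_l$, and fix $I\subset\{0,\dots,k-1\}$ with $\#I\le\epsilon k$. Consider the sequences $\bg$ such that $\gamma x(\bg)\in Z$ and every $j<k$ outside $I$ is good. Their initial words $(g_1,\dots,g_{j\ell})$, for $j\le k$, form a tree in which each vertex has at most $N^\ell$ children. If $j\notin I$ and $k_{i-1}\le j<k_i-j_0$, then by \eqref{branching} each vertex of level $j$ has at most $N^\ell r_*^{\beta_i}$ children. Multiplying over the levels, and summing over the at most $2^k$ sets $I$, gives
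\[
\mathfrak m(Z)\lesssim2^k\,r_*^{\,\sum_i\beta_i(k_i-k_{i-1})-(2n+2)\epsilon k}.
\]
Finally, $2^k\le r^{-\epsilon b_l}$ and $r_*^{k_i}\sim r^{b_i(1-\epsilon)/(1+\epsilon)}$. The resulting exponent of $r$ tends to the right side of \eqref{exponent} as $\epsilon\to0$. It therefore exceeds $\beta$ if $\epsilon$ was chosen small enough.
\end{proof}

\subsection{Proofs of the main results}
In each proof we apply Proposition~\ref{master} to the preimages of balls, and then use the mass distribution principle.

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound follows from \eqref{compare} and \eqref{bishopjones}. For the lower bound, let $O$ be a bounded open set meeting $\Lambda$, and let $Z$ be its intersection with a Euclidean ball of radius $r$. For $x,y\in Z$,
\[
d(x,y)\lesssim r^{1/2},\qquad\dist(y,x(\{0\}\times\R))=|\pi(x)-\pi(y)|\le2r .
\]
So \eqref{flat} holds with $\K_1$ trivial, $\K_2=\{0\}\times\R$ and $(b_1,b_2)=(\frac12,1)$. Hence $\dim_E\Lambda\ge\frac12\delta+\frac12\min\{\delta,2n\}$, as required.
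\end{proof}

\begin{proof}[Proof of Corollary~\ref{allgroups}]
Elements of $G$ are diffeomorphisms of the sphere, so we may conjugate $\Gamma$. If $\Sigma$ is totally real, we may assume that its boundary is $\V\cup\{\infty\}$ for some $V$. The two metrics agree on $\V$, so \eqref{bishopjones} gives the result.

Otherwise we may assume that the boundary of $\Sigma$ is $\mathbb H^l\cup\{\infty\}$, embedded in the standard way. If $l=0$, then $d$ is a multiple of $d_E^{1/2}$ on this set, and $\dim_E\Lambda=\delta/2$. If $l\ge1$, then $\Gamma$ acts on $\Sigma$ through a discrete subgroup of $PU(l+1,1)$ with the same $\delta$ and $\Lambda$. This subgroup fixes no point of $\overline\Sigma$ and preserves no proper totally geodesic subspace. It is therefore Zariski dense (see \cite[Section~4.4]{CG}), and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
The map $f$ is locally Lipschitz for $d$, which gives the upper bound. Let $p$ be the given point, and let $L:\C^n\to\R^k$ be the derivative of $w\mapsto f(p*(w,0))$ at $0$. The horizontal derivatives of $f-L\circ\pi$ are continuous and vanish at $p$. Integrating along horizontal curves shows that, for any $\eta'>0$, there is a ball $O'$ around $p$ on which
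\[
|f(y)-f(x)-L(\pi(y)-\pi(x))|\le\eta'd(x,y).
\]
The subgroup $\K_1=\ker L\times\R$ has codimension $k$, and $\dist(y,x\K_1)\sim|L(\pi(y)-\pi(x))|$. So if $\eta'$ is small enough, every set $Z=O'\cap f^{-1}(B(a,r))$ satisfies \eqref{flat} with $l=1$ and $b_1=1$. This gives the lower bound $\min\{\delta,k\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{coset}]
\emph{Right cosets.} By \eqref{cosets}, the derivative of $\PR$ at $(z,t)$ along the horizontal direction $v\in V$ is $(0,\omega(z,v))$. The first component of $\PR$ is $\pi_{V^\perp}\circ\pi$. So the derivative maps the horizontal plane onto $\V^\perp$ unless $\omega(z,\cdot)$ vanishes on $V$. This exceptional set is a proper linear subspace, and it cannot contain $\Lambda$. Theorem~\ref{smooth} gives the Euclidean formula in \eqref{right}.

For the quotient metric we use four results of \cite{HHR}. The identity from the quotient metric to the Euclidean metric is locally Lipschitz \cite[Lemma~3.1]{HHR}, which gives the lower bound. The map $\PR$ is Lipschitz into the quotient \cite[Lemma~2.1]{HHR}, which gives the upper bound $\delta$. Away from the set where $\omega(z,\cdot)$ vanishes on $V$, the quotient metric is locally bounded by a multiple of the Euclidean metric \cite[Lemma~3.2]{HHR}. That set is a bi-Lipschitz copy of $\mathbb H^{n-m}$ \cite[Corollary~2.3]{HHR}, and has dimension $2n+2-2m\le2n+1-m$. So the whole quotient has dimension $2n+1-m$, and \eqref{right} follows.

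\emph{Left cosets, upper bounds.} The right side of \eqref{leftE} is
\[
e=\tfrac12\min\{\delta,2n+2-m\}+\tfrac12\min\{\delta,2n-m\},
\]
and the right side of \eqref{leftH} is $e+\min\{\delta,1\}=e+\min\{e,1\}$. In a bounded region, a Kor\'anyi ball of radius $r$ lies within Euclidean distance $O(r^2)$ of a horizontal disc of radius $r$. The derivative of $\PL$ has rank $2n-m$ on horizontal planes. So the image of the ball lies within $O(r^2)$ of a disc of dimension $2n-m$ and radius $O(r)$. It can be covered by one Euclidean ball of radius $O(r)$, or by $O(r^{-(2n-m)})$ Euclidean balls of radius $r^2$. Hence
\[
\dim_E\PL(\Lambda)\le\min\{\delta,\,(\delta+2n-m)/2,\,2n+1-m\}=e .
\]
The upper bound in \eqref{leftH} follows from \eqref{compare}.

\emph{Left cosets, lower bounds.} Choose $p\in\Lambda$ with $v_0=\pi_V(\pi(p))\ne0$, and let $O$ be a small ball around $p$. For $x,y\in O$ write
\[
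x=\PL(x)*(v,0),\qquad y=\PL(y)*(v',0),\qquad\PL(x)^{-1}\PL(y)=(\zeta,\tau),
\]
where $v,v'\in V$ and $\zeta\in V^\perp$. The group law gives
\begin{equation}\label{difference}
x^{-1}y=\left(\zeta+v'-v,\ \tau-\tfrac12\omega(v+v',\zeta)\right)=(v'-v,0)*(\zeta,\tau-\omega(v',\zeta)).
\end{equation}
Suppose that $\PL(x)$ and $\PL(y)$ lie in a Euclidean ball of radius $r$. Then $|\zeta|+|\tau|\lesssim r$, and \eqref{difference} gives
\begin{equation}\label{twoscales}
\dist(y,x\V)\lesssim r^{1/2},\qquad\dist(y,x(V\times\R))=|\zeta|\lesssim r .
\end{equation}
So \eqref{flat} holds with $\K_1=\V$, $\K_2=V\times\R$ and $(b_1,b_2)=(\frac12,1)$. The codimensions are $2n+2-m$ and $2n-m$, and we obtain \eqref{leftE}.

Suppose instead that the two projections lie in a Kor\'anyi ball of radius $r$. Then \eqref{twoscales} still holds, and now $|\tau|\le r^2$. The last coordinate of $x^{-1}y$ is at most $d(x,y)^2$ in absolute value, and $|\zeta|\le d(x,y)$. So \eqref{difference} gives
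\[
|\omega(v_0,\zeta)|\le r^2+d(x,y)^2+\left|v_0-\tfrac12(v+v')\right||\zeta|\le r^2+2\diam(O)\,d(x,y).
\]
Let $\K_3=\{(z,t):\omega(v_0,z)=0\}$, which has codimension one. Then $\dist(y,x\K_3)=|\omega(v_0,\zeta)|/|v_0|$. If $O$ is small enough, \eqref{flat} holds for $\K_1,\K_2,\K_3$ with $(b_1,b_2,b_3)=(\frac12,1,2)$. This gives the lower bound $e+\min\{\delta,1\}$ and proves \eqref{leftH}.
\end{proof}

\section{Open questions}

\subsection*{Positive measure}
When $\delta>k$, Theorem~\ref{smooth} gives an image of full dimension. Must the image have positive Lebesgue measure? Must it have interior points? The first case to consider is $\pi(\Lambda)$ for a convex cocompact group with $\delta>2n$. Our argument is qualitative and does not decide this.

\subsection*{Patterson--Sullivan measures}
We work with measures on subsystems, and these change with $\epsilon$. Suppose that $\Gamma$ is Zariski dense and has finite Bowen--Margulis--Sullivan measure. Does the Patterson--Sullivan measure itself have Euclidean dimension $\min\{\delta,n+\delta/2\}$?

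\subsection*{Other rank one spaces}
The boundaries of the quaternionic and octonionic hyperbolic spaces also carry equivariant families of projections along the centre. We expect Theorem~\ref{main} to hold there, with $2n$ replaced by the dimension of the horizontal layer. We have not carried out the details.

\appendix

\section{A tube estimate}\label{tubes}

The following estimate was used in Lemma~\ref{typical}. Its Fourier analytic part is an argument of Falconer type, as in \cite{EIT}. Related $L^2$ estimates for $n=1$ appear in \cite{FO}.

\begin{lemma}\label{tube}
Let $V\in G_h(n,m)$ and $0<p\le2n+2$. Let $\nu$ be a probability measure on a bounded subset of $\Hn$, with $\nu(B(x,r))\lesssim r^p$ for all $x$ and $r$. Then for $0<r<1/2$,
\[
\int_{U(n)}\int\nu\{y:\dist(Ry,(Rx)\V)\le r\}\,d\nu(x)\,dR\lesssim r^{\min\{p,2n+2-m\}}\log^2(1/r).
\]
\end{lemma}

\begin{proof}
Write $t(x,y)$ for the last coordinate of $x^{-1}y$, and put
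\[
q=\max\{0,\min\{1,p-n-1\}\}.
\]

\emph{Step 1.} We claim that if $\nu_0$ is supported in $B(0,3)$ and $\nu_0(B(x,r))\lesssim r^p$, then
\begin{equation}\label{slab}
(\nu_0\times\nu_0)\{|t(x,y)|\le\varrho\}\lesssim\|\nu_0\|\,\varrho^{q}\log(2/\varrho)\qquad\text{for }0<\varrho\le1 .
\end{equation}
This is trivial if $q=0$, so assume that $p>n+1$. In a bounded region, a Euclidean ball of radius $r\le1$ is covered by $O(1/r)$ Kor\'anyi balls of radius $r$. Its mass is therefore $O(r^{p-1})$. By Plancherel's theorem, the Euclidean Fourier transform satisfies
\begin{equation}\label{energy}
\int_{|(\zeta,\lambda)|\le L}|\widehat{\nu_0}(\zeta,\lambda)|^2\,d\zeta\,d\lambda\lesssim\|\nu_0\|L^{2n+2-p}\qquad\text{for }L\ge1 .
\end{equation}
Let $I(\lambda)=\iint e^{i\lambda t(x,y)}\,d\nu_0(x)\,d\nu_0(y)$. Take a smooth compactly supported function $\chi$ on $\C^n$, equal to one on $\{|z|\le3\}$, and put
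\[
F(z)=\chi(z)\int e^{i\lambda(t'-\frac12\omega(z,z'))}\,d\nu_0(z',t')=\chi(z)\,\widehat{\nu_0}(\lambda iz/2,-\lambda).
\]
Then
\[
I(\lambda)=\int F(z)e^{-i\lambda t}\,d\nu_0(z,t)=(2\pi)^{-2n}\int\widehat F(\zeta)\,\widehat{\nu_0}(-\zeta,\lambda)\,d\zeta .
\]
Let $|\lambda|\ge1$. For a suitable constant $C$, a change of variables gives
\[
\|F\|_2^2\lesssim|\lambda|^{-2n}\int_{|\zeta|\le C|\lambda|}|\widehat{\nu_0}(\zeta,\lambda)|^2\,d\zeta .
\]
Also $\widehat F(\zeta)=\int e^{i\lambda t'}\widehat\chi(\zeta-\lambda iz'/2)\,d\nu_0(z',t')$, which is $O(\|\nu_0\||\zeta|^{-2n-2})$ for $|\zeta|>C|\lambda|$. By Cauchy--Schwarz,
\[
|I(\lambda)|\lesssim|\lambda|^{-n}\int_{|\zeta|\le C|\lambda|}|\widehat{\nu_0}(\zeta,\lambda)|^2\,d\zeta+\|\nu_0\|^2|\lambda|^{-2}.
\]
Majorize the indicator of $[-\varrho,\varrho]$ by a multiple of a Fej\'er kernel, and use \eqref{energy}. The left side of \eqref{slab} is then
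\[
\lesssim\varrho\int_{|\lambda|\le1/\varrho}|I(\lambda)|\,d\lambda\lesssim\|\nu_0\|\,\varrho\sum_{\substack{1\le L\le1/\varrho\\ L\text{ dyadic}}}\left(1+L^{n+2-p}\right).
\]
This proves \eqref{slab}.

Now let $r\le D\lesssim1$. Cover the support of $\nu$ by balls of radius $D$ whose triples have bounded overlap. Translate and dilate each triple to $B(0,3)$, and apply \eqref{slab} to $D^{-p}$ times the image of the restriction of $\nu$. Summing over the balls gives
\begin{equation}\label{slabD}
(\nu\times\nu)\{d(x,y)\le D,\ |t(x,y)|\lesssim rD\}\lesssim D^p(r/D)^q\log(1/r).
\end{equation}

\emph{Step 2.} Write $x^{-1}y=(z,t)$, and $Rz=a+b$ with $a\in V$ and $b\in V^\perp$. If $\dist(Ry,(Rx)\V)\le r$, then $(Rz,t)\in\V*\overline{B(0,r)}$. This implies
\begin{equation}\label{intube}
|b|\le r,\qquad\left|t-\tfrac12\omega(a,b)\right|\lesssim r^2 .
\end{equation}
Fix a large constant $C_1$. Pairs with $d(x,y)\le C_1r$ contribute $O(r^p)$ to the integral in the lemma. For the other pairs, \eqref{intube} forces $|z|\sim d(x,y)$, $|z|\ge2r$ and $|t|\lesssim r|z|$.

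The vector $Rz$ is uniformly distributed on the sphere of radius $|z|$. So $b$ is independent of $a'=a/|a|$, and its density is $O(|z|^{-(2n-m)})$ on $\{|b|\le r\}$. There we have $\omega(a,b)=|z|\,\omega(a',b)+O(r^2)$. The linear functional $\omega(a',\cdot)$ has norm one on $V^\perp$, because $ia'\in V^\perp$. Thus, given $a'$, \eqref{intube} confines $b$ to a box with $2n-m-1$ sides of length $O(r)$ and one side of length $O(r^2/|z|)$. The probability of \eqref{intube} is therefore $O((r/|z|)^{2n+1-m})$.

By \eqref{slabD}, the pairs with $D/2<d(x,y)\le D$ contribute
\[
\lesssim D^p(r/D)^{2n+1-m+q}\log(1/r).
\]
Since $m\le n$, we have $2n+1-m+q\ge\min\{p,2n+2-m\}$. So this contribution is $\lesssim r^{\min\{p,2n+2-m\}}\log(1/r)$. Summing over dyadic $D$ proves the lemma.
\end{proof}

\section{Construction of a contracting system with large dimension}\label{construction}

We prove Lemma~\ref{system} by a variant of the construction of Bishop and Jones \cite{BJ}. We use the convergence property of $G$: if $g_jo\to a^+$ and $g_j^{-1}o\to a^-$ for boundary points $a^\pm$, then $g_jp\to a^+$ for every $p\ne a^-$.

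Choose a finitely generated subgroup of $\Gamma$ whose Zariski closure has the largest possible dimension. This dimension is positive, since $\Gamma$ contains a loxodromic element. The identity component of the closure is normalized by $\Gamma$, hence by the simple group $G$, so the subgroup is Zariski dense. Let $F$ be a finite generating set for it that contains the identity.

Put $s=\delta-\epsilon/2$. Call a pair $(a^+,a^-)$ of boundary points \emph{heavy} if, for each of its neighbourhoods $\mathcal N$ in the square of the compactified hyperbolic space,
\[
\sum_{g\in\Gamma,\ (go,g^{-1}o)\in\mathcal N}e^{-s|g|}=\infty .
\]
Heavy pairs exist by compactness and discreteness. Multiplying on the left and on the right by fixed elements shows that the set of heavy pairs is invariant under $\Gamma\times\Gamma$. All $\Gamma$-orbits in the boundary are infinite. So there is a heavy pair with $\infty\notin Fa^+$ and $a^-\notin Fa^+\cup\{\infty\}$.

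Let $X$ and $Y$ be the closed $c$-neighbourhoods of $Fa^+$ and of $a^-$, with $c$ so small that they are disjoint. Choose $C_0$ as in (a). By the convergence property, there is a neighbourhood $\mathcal N$ of $(a^+,a^-)$ such that, whenever $(go,g^{-1}o)\in\mathcal N$ and $f\in F$,
\[
d(fg\infty,fa^+)<c/2,\qquad d((fg)^{-1}\infty,a^-)<c/2,\qquad\lambda(fg)\le1 .
\]
In the decomposition \eqref{ford} of $fg$, every factor except the dilation lies in a fixed compact subset of $G$. Since $|D_\lambda|=|\log\lambda|+O(1)$, it follows that $\lambda(fg)\sim e^{-|g|}$.

For an integer $T$, let $\A_T$ be the set of $g\in\Gamma$ with $(go,g^{-1}o)\in\mathcal N$ and $T\le|g|<T+1$. Since the pair is heavy, $\#\A_T\ge e^{sT}/T^2$ for infinitely many $T$. Take such a $T$ large, and put
\[
\A=F\A_T,\qquad\rho=C_1e^{-T},
\]
where $C_1$ is a large constant independent of $T$. Then (b) and the bound on $N$ hold, and (a) follows from \eqref{distortion}.

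Suppose that $g,g'\in\A$, and that $gX$ and $g'X$ meet a common set of diameter at most $\rho$. Then $d(g\infty,g'\infty)\lesssim e^{-T}$ and $\lambda(g)\sim\lambda(g')\sim e^{-T}$. By \eqref{ford}, $g^{-1}g'$ lies in a compact subset of $G$ that does not depend on $T$. As $\Gamma$ is discrete, the number of such $g'$ is bounded independently of $T$. This gives (c) for large $T$.

Finally, the Zariski closure of the semigroup generated by $\A$ is a group. It contains $(fg)g^{-1}=f$ for every $f\in F$ and $g\in\A_T$, so it equals $G$. This proves (d). \qed

\end{document}
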